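\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Sparse bounds with tails]{Sparse bounds with tails and the conjectures\\ of Muckenhoupt and Rubio de Francia}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 42B20. Secondary: 42B25}
\keywords{Sparse operators, $C_p$ weights, Coifman--Fefferman inequality, Fefferman--Stein inequality, Rubio de Francia square function}

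\begin{document}

\begin{abstract}
We prove Muckenhoupt's $C_p$ conjecture: for $1<p<\infty$, the Coifman--Fefferman inequality
\[
\|Tf\|_{L^p(w)}\lesssim \|Mf\|_{L^p(w)}
\]
holds for all Calder\'on--Zygmund operators $T$ if and only if $w\in C_p$. The same condition characterizes the Fefferman--Stein inequality for the sharp maximal function. Both inequalities follow from a single estimate for sparse operators, with optimal linear dependence on the $C_p$ characteristic. We also disprove the conjecture of Rubio de Francia that his square function is bounded on $L^2(w)$ for all $w\in A_1$. It fails for explicit weights with $A_1$ characteristic arbitrarily close to $1$.
\end{abstract}
\maketitle

\section{Main results and context}\label{s1}

Sparse domination, which originates in the work of Lerner \cite{Le13}, reduces weighted inequalities for singular integrals to inequalities for positive averaging operators. Culiuc, Di Plinio and Ou \cite{CDO} showed that, for a given pair of functions, one sparse form controls all the operators satisfying the hypotheses of the $T(1)$ theorem. Most of the sharp weighted theory can be read off from bounds of this kind.

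This article concerns two conjectures from the 1980s which such bounds miss by an arbitrarily small change of exponent. In both, one must account for what happens outside of a cube as well as inside. The difficulty is that the tails of a family of disjoint cubes can pile up on a Cantor set. We show that a $C_p$ weight cannot take advantage of this accumulation, which proves the conjecture of Muckenhoupt. We then show that a suitably oscillating function can, which disproves the conjecture of Rubio de Francia.

\subsection{Main results}
Cubes in $\R^d$ are half-open, with sides parallel to the axes. We write
\[
\av{f}_Q:=\frac1{|Q|}\int_Q|f|,\qquad Mf(x):=\sup_{Q\ni x}\av f_Q,\qquad
M^\sharp f(x):=\sup_{Q\ni x}\,\inf_{c\in\mathbb C}\av{f-c}_Q .
\]
A weight is a nonnegative locally integrable function $w\neq0$, which may vanish on large sets. Fix $1<p<\infty$ and define the \emph{tail} of $w$ at $Q$ by
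\[
\tau(Q):=\int_{\R^d}(M\one_Q)^p\,w .
\]
We always assume that the tails are finite. Otherwise $\|Mf\|_{L^p(w)}=\infty$ for all $f\ne0$, and the estimates below have no content. The weight belongs to $C_p$ if there are $C,\varepsilon>0$ such that
\[
w(E)\le C\Big(\frac{|E|}{|Q|}\Big)^{\varepsilon}\tau(Q)
\]
for all cubes $Q$ and all measurable $E\subset Q$. Replacing $\tau(Q)$ by $w(Q)$ gives the smaller class $A_\infty$. We measure $C_p$ weights by
\[
[w]_{C_p}:=1+\sup_Q\frac1{\tau(Q)}\int_Q M(w\one_Q).
\]
Apart from the summand $1$, this characteristic is due to Canto, who proved the following.

\begin{proposition}[\cite{Ca}]\label{canto}
A weight $w$ belongs to $C_p$ if and only if $[w]_{C_p}<\infty$. In that case, for every cube $Q$,
\begin{equation}\label{RH}
\av{w^r}_Q^{1/r}\le C\,\frac{\tau(Q)}{|Q|},\qquad r=1+\frac{c}{[w]_{C_p}},
\end{equation}
where $C,c>0$ depend only on $d$ and $p$.
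\end{proposition}

A collection $\cS$ of cubes is $\eta$-\emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\cS$, with $|E_Q|\ge\eta|Q|$. A function $m$ from the cubes of $\R^d$ to $[0,\infty)$ is \emph{superadditive} if $\sum_j m(Q_j)\le m(Q)$ whenever the $Q_j$ are pairwise disjoint cubes contained in $Q$. For such a function we set
\[
\av m_Q:=\frac{m(Q)}{|Q|},\qquad Mm(x):=\sup_{Q\ni x}\av m_Q .
\]
The two basic examples are $m(Q)=\int_Q|f|$ and $m(Q)=\inf_c\int_Q|f-c|$, for which $Mm$ is $Mf$ and $M^\sharp f$ respectively.

\begin{theorem}\label{sparse}
Let $1<p<\infty$ and $w\in C_p$. For every superadditive $m$ and every $\eta$-sparse collection $\cS$,
\begin{equation}\label{mainest}
\Big\|\sum_{Q\in\cS}\av m_Q\one_Q\Big\|_{L^p(w)}\le C\,[w]_{C_p}\,\|Mm\|_{L^p(w)},
\end{equation}
where $C$ depends only on $d$, $p$ and $\eta$.
\end{theorem}

Section \ref{s2} contains the proof. To apply the theorem, say that an operator $T$ has a \emph{sparse bound} if there are $C_T,\eta>0$ such that, for all bounded compactly supported $f_1,f_2$, some $\eta$-sparse collection $\cS$ satisfies
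\begin{equation}\label{form}
\Big|\int_{\R^d} (Tf_1) f_2\Big|\le C_T\sum_{Q\in\cS}|Q|\av{f_1}_Q\av{f_2}_Q .
\end{equation}
By \cite[Theorem 2]{CDO}, this holds uniformly over the singular integrals satisfying the normalized hypotheses of the David--Journ\'e theorem. It also holds for every $L^2$ bounded Calder\'on--Zygmund operator with Dini continuous kernel, and for its maximal truncation \cite{Lac,HRT}.

\begin{theorem}\label{Cp}
Let $1<p<\infty$ and let $w$ be a weight on $\R^d$.
\begin{itemize}
\item[(a)] If $w\in C_p$ and $T$ has a sparse bound, then for all bounded compactly supported $f$
\[
\|Tf\|_{L^p(w)}\le C\,C_T\,[w]_{C_p}\|Mf\|_{L^p(w)} .
\]
\item[(b)] If $w\in C_p$, then for all integrable compactly supported $f$
\[
\|f\|_{L^p(w)}\le C\,[w]_{C_p}\|M^\sharp f\|_{L^p(w)} .
\]
\item[(c)] Conversely, suppose that $\|R_jf\|_{L^p(w)}\le N\|Mf\|_{L^p(w)}$ for the Riesz transforms $R_1,\dots,R_d$ and all $f$ as in \textup{(a)}, or that $\|f\|_{L^p(w)}\le N\|M^\sharp f\|_{L^p(w)}$ for all $f$ as in \textup{(b)}. Then $[w]_{C_p}\le C(1+N)$.
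\end{itemize}
The constants $C$ depend only on $d$, $p$ and, in \textup{(a)}, on $\eta$.
\end{theorem}

Part (a) for the Hilbert transform is Muckenhoupt's conjecture. Part (c) is a quantitative form of known results \cite{Mu,Sa,Ya}. It shows that the linear dependence in (a) and (b) is the correct one for each individual weight.

\begin{proof}
For (a), let $g$ be a bounded compactly supported function such that $gw$ is bounded. With $f_1=f$ and $f_2=gw$, the sum in \eqref{form} equals $\int\big(\sum_{Q\in\cS}\av f_Q\one_Q\big)|g|w$. Apply H\"older's inequality and \eqref{mainest}, and take the supremum over all such $g$ with $\|g\|_{L^{p'}(w)}=1$.

For (b), let $m(Q)=\inf_c\int_Q|f-c|$ and let $f_Q$ be the mean value of $f$ on $Q$. Every cube $Q_0$ contains a $\frac12$-sparse collection $\cS$ such that
\[
|f-f_{Q_0}|\le C\sum_{Q\in\cS}\av m_Q\one_Q\qquad\text{a.e.\ on }Q_0 .
\]
This well-known estimate, see for instance \cite{LOR}, comes from iterating the Calder\'on--Zygmund decomposition of $|f-f_Q|$ on $Q$ at height $2\av{f-f_Q}_Q$. Apply \eqref{mainest}, let $Q_0$ increase to $\R^d$, and use Fatou's lemma.

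For (c), fix $Q$ with $w(Q)>0$ and set $\beta=\log^+\big(M(w\one_Q)/\av w_Q\big)$. This function vanishes off $3Q$, and $\int\beta\le C|Q|$ by the weak type of $M$. Moreover $\|\beta\|_{\mathrm{BMO}}\le C$ by \cite{CR}. Hence $M^\sharp\beta\le CM\one_Q$. By Wiener's $L\log L$ inequality,
\[
\int_QM(w\one_Q)\le Cw(Q)+C\int_Q\beta w\le C\tau(Q)+C\tau(Q)^{1/p'}\|\beta\one_Q\|_{L^p(w)} .
\]
It remains to see that $\|\beta\one_Q\|_{L^p(w)}\le C(1+N)\tau(Q)^{1/p}$. Under the second hypothesis this is now clear. Under the first, use \cite{FS} to write $\beta=g_0+\sum_jR_jg_j$ modulo constants, with $\|g_j\|_\infty\le C$. The function $\beta-\sum_jR_j(g_j\one_{3Q})$ has oscillation and mean value on $Q$ bounded by $C$. Thus $\beta\le C+\sum_j|R_j(g_j\one_{3Q})|$ on $Q$, and we conclude because $M(g_j\one_{3Q})\le CM\one_Q$.
\end{proof}

We come to the second conjecture. For an interval $I\subset\R$, let $S_I$ be the Fourier multiplier with symbol $\one_I$. The Rubio de Francia square function of a family $\cI$ of pairwise disjoint intervals is
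\[
G_\cI f:=\Big(\sum_{I\in\cI}|S_If|^2\Big)^{1/2}.
\]
By Plancherel's theorem, $\|G_\cI f\|_2\le\|f\|_2$. The conjecture asserts that $G_\cI$ is bounded on $L^2(w)$ whenever $w\in A_1$, that is, whenever $[w]_{A_1}:=\|Mw/w\|_\infty$ is finite.

\begin{theorem}\label{rdf}
For every $\varepsilon>0$ there are a weight $w\ge1$ on $\R$ with $[w]_{A_1}\le1+\varepsilon$, a family $\cI$ of pairwise disjoint bounded intervals, and a function $f\in L^2(w)$ such that $G_\cI f\notin L^2(w)$.
\end{theorem}

The construction is carried out in Section \ref{s3}.

\subsection{Context}
Coifman and Fefferman \cite{CF} proved the inequality in Theorem \ref{Cp}(a) for Calder\'on--Zygmund operators and $A_\infty$ weights. In 1981, Muckenhoupt \cite{Mu} introduced the $C_p$ condition, showed that it is necessary in the case of the Hilbert transform, and conjectured that it is sufficient. Sawyer \cite{Sa} extended the necessity to the Riesz transforms and proved that $C_q$ is sufficient for any $q>p$. Yabuta \cite{Ya} obtained the same pair of results for the Fefferman--Stein inequality. The gap cannot be closed by self-improvement, since Kahanp\"a\"a and Mejlbro \cite{KM} constructed $C_p$ weights which belong to no $C_q$ with $q>p$.

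More recently, Sawyer's theorem was extended to other operators and to sparse forms in \cite{CLPR,CLRT}. Canto \cite{Ca} quantified it, with a bound of order $[w]_{C_q}\log(e+[w]_{C_q})$ for $q>p$. Lerner \cite{Le20} characterized the weak type versions of the two inequalities by a formally stronger condition $SC_p$, which involves families of disjoint cubes. To our knowledge the sufficiency of $C_p$ was open even for the weak type inequalities.

Sawyer's proof, like ours, leads to a weighted sum of tails $\sum_P\av f_P^p\,\tau(P)$ over stopping cubes $P$. At the exponent $p$ this sum can be far larger than $\|Mf\|_{L^p(w)}^p$: when $f$ is close to a point mass, the same tail is counted once for each scale. Our main observation is that a tail is needed only at those cubes where the mass of $f$ splits. Accordingly, in this sum we replace the $p$-th power of the mass $m(P)=\int_P|f|$ by
\[
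m(P)^p-\sum_{P'}m(P')^p,
\]
where $P'$ runs over the next generation of stopping cubes. The modified sum telescopes, and we bound it by $\|Mf\|^p_{L^p(w)}$ plus a small multiple of itself. The remaining tools are classical: principal cubes, Vitali's covering lemma, and duality combined with a reverse H\"older inequality, as in \cite{CLRT}. Our distinction between dominant and minor cubes is a relative of the heavy-light decomposition of a tree.

Rubio de Francia \cite{RdF} proved in 1985 that $G_\cI$ is bounded on $L^p(w)$ for $p>2$ and $w\in A_{p/2}$, and conjectured the limiting case $p=2$. The closest results known to us are those of Di Plinio, Fl\'orez-Amatriain, Parissis and Roncal \cite{DFPR}. They prove a pointwise sparse bound for $G_\cI$ and deduce the weak type $(2,2)$ inequality for $A_1$ weights. They also verify the conjecture for even, radially decreasing $A_1$ weights, and in full for the Walsh analogue of $G_\cI$. Theorem \ref{rdf} shows that their weak type estimate cannot be upgraded, and that here the dyadic model gives the wrong answer. Our example is a product of Riesz type, in which a tiny fraction of the $L^2$ mass is displaced at each of very many scales. A similar accumulation over scales drives the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD}.

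\section{Proof of Theorem \ref{sparse}}\label{s2}

In this section, constants $C$ depend only on $d,p,\eta$ and may change at each occurrence. We write $[w]$ for $[w]_{C_p}$.

\subsection{Reductions and tails}
Let $\mathfrak D$ consist of the $3^d$ dyadic lattices
\[
\big\{2^{-k}\big([0,1)^d+j+(-1)^k\alpha\big):k\in\Z,\ j\in\Z^d\big\},\qquad\alpha\in\{0,\tfrac13,\tfrac23\}^d .
\]
As is well known, every cube $Q$ lies in a cube $Q^*$ of one of these lattices with $|Q^*|\le C|Q|$. Since $m$ is monotone, $\av m_Q\le C\av m_{Q^*}$. By sparseness, at most $C$ cubes of $\cS$ share the same $Q^*$. We may therefore assume that $\cS$ is contained in one lattice of $\mathfrak D$ and, by monotone convergence, that it is finite.

Next, we replace $m(R)$ by the maximum of $\sum_{Q\in\mathcal T}m(Q)$ over all families $\mathcal T\subset\cS$ of pairwise disjoint cubes contained in $R$. The new function is superadditive, does not exceed $m$, and agrees with $m$ on $\cS$. Thus we may also assume that
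\begin{equation}\label{finite}
m\text{ is bounded, and }m(R)=0\text{ unless }R\text{ contains a cube of }\cS .
\end{equation}

Let $\D$ be any lattice of $\mathfrak D$. For $Q,P\in\D$ and $x\in P$ we set
\[
b(Q):=\sum_{R\in\D,\ R\supset Q}\frac{w(3R)}{|R|^p},\qquad
M_Pw(x):=\sup_{R\in\D,\ x\in R\subset P}\frac{w(3R)}{|R|}.
\]
The symbol $\subset$ always allows equality. The function $M\one_Q(x)$ is comparable to $(1+|x-c_Q|/\ell(Q))^{-d}$, where $c_Q$ and $\ell(Q)$ are the center and the sidelength of $Q$. Hence
\begin{equation}\label{taub}
C^{-1}\tau(Q)\le|Q|^pb(Q)\le C\tau(Q),\qquad\tau(9Q)\le C\tau(Q).
\end{equation}
In particular $b$ is finite, and tends to zero along the ancestors of any cube. Since $p>1$, summing a geometric series gives, for $Q\subset P$ in $\D$,
\begin{equation}\label{bdiff}
|Q|^{p-1}\big(b(Q)-b(P)\big)\le C\max_{R\in\D,\ Q\subset R\subset P}\frac{w(3R)}{|R|}\le C\inf_QM_Pw .
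\end{equation}

\subsection{Construction of the stopping cubes}
Let $\D\in\mathfrak D$ and $K=2^{d+1}$. For $k\in\Z$, let $\cP_k$ be the collection of maximal cubes $P\in\D$ with $\av m_P>K^k$. By \eqref{finite}, only finitely many cubes of $\D$ satisfy this inequality, and none does if $k$ is large. By maximality,
\begin{equation}\label{level}
K^k<\av m_P\le\tfrac12K^{k+1},\qquad P\in\cP_k .
\end{equation}
Put $\cP=\bigcup_k\cP_k$. Each cube of $\cP_{k+1}$ is strictly contained in exactly one $P\in\cP_k$, and we call it a \emph{child} of $P$. We write $\ch(P)$ for the set of children. Their total measure is at most $m(P)/K^{k+1}\le|P|/2$, so $\cP$ is $\frac12$-sparse.

Let $\cC(P)$ be the set of cubes of $\D$ which are contained in $P$ but in no child of $P$. Every $R\in\D$ with $m(R)>0$ belongs to exactly one $\cC(P)$, and
\begin{equation}\label{upper}
\av m_R\le K^{k+2},\qquad R\in\cC(P)\cup\ch(P),\quad P\in\cP_k .
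\end{equation}
A cube $R\in\cC(P)\cup\ch(P)$ is \emph{dominant in $P$} if $m(R)>m(P)/2$, and \emph{minor in $P$} otherwise. By \eqref{level} and \eqref{upper},
\begin{equation}\label{dom}
|R|\ge\frac{|P|}{2K^2}\qquad\text{if $R$ is dominant in $P$}.
\end{equation}
In particular at most $C$ cubes are dominant in $P$. Finally, we define
\[
\phi_P:=\sup_{R\text{ minor in }P}\av m_R\one_R,\qquad
\gamma_P:=m(P)^p-\sum_{P'\in\ch(P)}m(P')^p\ge0 .
\]

\subsection{Main line of proof of \eqref{mainest}}
The argument rests on two lemmas. The first one involves only $m$, and says that the minor cubes are controlled by the amount of splitting.

\begin{lemma}\label{split}
For every $P\in\cP$ we have $\displaystyle |P|^{p-1}\int_P\phi_P^p\le C\gamma_P$.
\end{lemma}

The second one involves only $w$. It says that, above the level set by the tail, a $C_p$ weight behaves like an $A_\infty$ weight.

\begin{lemma}\label{weight}
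Let $\mathcal Q\subset\D$ be a finite collection of pairwise disjoint cubes and let $0<\kappa<1$. Then
\[
\sum_{P\in\mathcal Q}\int_P\big(M_Pw-\kappa|P|^{p-1}b(P)\big)_+\le\frac C\kappa\,[w]\;w\Big(\bigcup_{P\in\mathcal Q}3P\Big).
\]
\end{lemma}

We take the lemmas for granted for now, and consider the four quantities
\begin{align*}
V&:=\int_{\R^d}(Mm)^pw, &
X&:=\int_{\R^d}\sup_{Q\ni x}\av m_Q^p\av w_Q\dd x,\\
Y_\D&:=\sum_{P\in\cP}\int_P\phi_P^p\,M_Pw, &
Z_\D&:=\sum_{P\in\cP}\gamma_P\,b(P).
\end{align*}
The supremum in $X$ is over all cubes. Let $Y$ and $Z$ be the sums of $Y_\D$ and $Z_\D$ over $\D\in\mathfrak D$. For $R\in\D$, the sum of $\gamma_P$ over $P\subset R$ telescopes to the sum of $m(P)^p$ over the maximal $P\subset R$, and is therefore at most $m(R)^p$. Hence, by \eqref{finite} and the finiteness of $b$,
\begin{equation}\label{Zfin}
Z_\D\le\sum_{R\in\D}m(R)^p\,\frac{w(3R)}{|R|^p}<\infty .
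\end{equation}
If $P\in\cP_k$, then $Mm\ge\av m_{3P}>3^{-d}K^k$ on $3P$. Summing a geometric series,
\begin{equation}\label{Vsum}
\sum_{k\in\Z}K^{kp}\,w\Big(\bigcup_{P\in\cP_k}3P\Big)\le CV .
\end{equation}

\smallskip\noindent\emph{Estimate of $Y$.} For $P\in\cP_k$ we have $\phi_P\le K^{k+2}$ by \eqref{upper}, so that
\[
\phi_P^p\,M_Pw\le K^{(k+2)p}\big(M_Pw-\kappa|P|^{p-1}b(P)\big)_++\kappa|P|^{p-1}b(P)\,\phi_P^p .
\]
We integrate over $P$ and sum. For the first term we use Lemma \ref{weight} with $\mathcal Q=\cP_k$, followed by \eqref{Vsum}. For the second we use Lemma \ref{split}. The outcome is
\begin{equation}\label{Yest}
Y\le\frac C\kappa\,[w]\,V+C\kappa Z,\qquad0<\kappa<1 .
\end{equation}

\smallskip\noindent\emph{Estimate of $X$.} At the price of a constant, the supremum in $X$ may be restricted to cubes $R$ of the lattices $\D\in\mathfrak D$. Let $R\in\cC(P)$. If $R$ is minor in $P$, then $\av m_R^p\av w_R\le\phi_P^p\,M_Pw$ on $R$. If $R$ is dominant in $P$, then $\av m_R^p\av w_R\le C\av m_P^p\av w_P$ by \eqref{dom}. Since $\sum_{P\in\cP}\av m_P^p\,w(P)\le CV$ by \eqref{level} and \eqref{Vsum}, we obtain
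\begin{equation}\label{Xest}
X\le CV+CY .
\end{equation}

\smallskip\noindent\emph{Estimate of $Z$.} We sum by parts. Each value $b(Q)$, $Q\in\cP$, is the sum of the nonnegative increments $b(P')-b(P)$ over the pairs with $P'\in\ch(P)$ and $P'\supset Q$. Moreover, the sum of $\gamma_Q$ over the cubes $Q\in\cP$ contained in $P'$ equals $m(P')^p$. Therefore
\[
Z_\D=\sum_{P\in\cP}\ \sum_{P'\in\ch(P)}m(P')^p\big(b(P')-b(P)\big).
\]
If $P'$ is minor in $P$, then by \eqref{bdiff} the corresponding term is at most
\[
C\av m_{P'}^p\,|P'|\inf_{P'}M_Pw\le C\int_{P'}\phi_P^p\,M_Pw .
\]
These terms add up to at most $CY_\D$. Each $P$ has at most one dominant child, and by \eqref{bdiff} and \eqref{dom} its term is at most
\[
C\av m_P^p\,w(3P)\le C|P|\,\av m_{3P}^p\av w_{3P}.
\]
As $\cP$ is sparse, these terms add up to at most $CX$. We have shown that
\begin{equation}\label{Zest}
Z\le CX+CY .
\end{equation}

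Together, \eqref{Yest}, \eqref{Xest} and \eqref{Zest} give $Z\le C\kappa^{-1}[w]V+C\kappa Z$, with $C$ independent of $\kappa$. We choose $\kappa$ small and absorb the last term, which is legitimate by \eqref{Zfin}. Using \eqref{Yest} once more,
\begin{equation}\label{YZ}
Y+Z\le C[w]\,V .
\end{equation}

\smallskip\noindent\emph{Conclusion.} Now let $\D$ be the lattice containing $\cS$. We discard the cubes with $m(Q)=0$. Each remaining $Q\in\cS$ lies in a unique $\cC(P)$. We place it in $\cS_1$ if it is dominant in $P$ and in $\cS_2$ if it is minor in $P$. The dominant cubes are controlled pointwise, since \eqref{dom} and \eqref{level} give
\begin{equation}\label{S1}
\sum_{Q\in\cS_1}\av m_Q\one_Q\le C\sum_{P\in\cP}\av m_P\one_P\le C\,Mm .
\end{equation}
For $Q\in\cS_2\cap\cC(P)$, we deduce from \eqref{taub} and \eqref{bdiff} that
\begin{align*}
\av m_Q^p\,\tau(Q)&\le C\av m_Q^p|Q|\Big(\inf_QM_Pw+|P|^{p-1}b(P)\Big)\\
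&\le C\int_{E_Q}\phi_P^p\,\big(M_Pw+|P|^{p-1}b(P)\big).
\end{align*}
The sets $E_Q$ are disjoint, so Lemma \ref{split} and \eqref{YZ} yield
\begin{equation}\label{S2}
\sum_{Q\in\cS_2}\av m_Q^p\,\tau(Q)\le C(Y+Z)\le C[w]\,V .
\end{equation}

Let $r$ be as in \eqref{RH}, let $s=(pr)'<p'$, and let $g\ge0$ have norm one in the unweighted space $L^{p'}$. H\"older's inequality and \eqref{RH} give
\begin{align*}
\sum_{Q\in\cS_2}\av m_Q\int_Qw^{1/p}g
&\le\sum_{Q\in\cS_2}\av m_Q\,|Q|\,\av{w^r}_Q^{1/(pr)}\av{g^s}_Q^{1/s}\\
&\le C\Big(\sum_{Q\in\cS_2}\av m_Q^p\,\tau(Q)\Big)^{1/p}\Big(\sum_{Q\in\cS_2}|Q|\av{g^s}_Q^{p'/s}\Big)^{1/p'}.
\end{align*}
By sparseness and the maximal theorem in $L^{p'/s}$, the last sum is at most
\[
C\int_{\R^d}\big(M(g^s)\big)^{p'/s}\le C\Big(\frac{p'}s\Big)'=C\,\frac{pr'}s\le C[w].
\]
By \eqref{S2} and duality,
\[
\Big\|\sum_{Q\in\cS_2}\av m_Q\one_Q\Big\|_{L^p(w)}\le C\big([w]V\big)^{1/p}[w]^{1/p'}=C[w]\,\|Mm\|_{L^p(w)} .
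\]
Together with \eqref{S1}, this is \eqref{mainest}. Only the two lemmas remain to be proved.

\subsection{Proof of Lemma \ref{split}}
Let $P\in\cP_k$. If $P$ has a dominant child $P_1$, put $\rho=m(P)-m(P_1)$. Otherwise put $\rho=m(P)$. A cube which is minor in $P$ is not contained in $P_1$, and it cannot contain $P_1$ because $m$ is monotone. So it is disjoint from $P_1$. By superadditivity, in both cases,
\begin{equation}\label{rho}
\sum_jm(R_j)\le\rho\qquad\text{if the $R_j$ are pairwise disjoint and minor in $P$}.
\end{equation}
We apply this to the minor children. Since $m(P)^p-(m(P)-\rho)^p\ge m(P)^{p-1}\rho$, we get
\[
\gamma_P\ge m(P)^{p-1}\rho-\Big(\frac{m(P)}2\Big)^{p-1}\rho=(1-2^{1-p})\,m(P)^{p-1}\rho .
\]
Next we apply \eqref{rho} to the maximal minor cubes $R$ with $\av m_R>t$, and find that $|\{\phi_P>t\}|\le\rho/t$. By \eqref{upper} and \eqref{level},
\[
\int_P\phi_P^p\le p\rho\int_0^{K^{k+2}}t^{p-2}\dd t\le C\av m_P^{p-1}\rho .
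\]
The lemma follows by comparing the last two displays.\qed

\subsection{Proof of Lemma \ref{weight}}
Call $R\in\D$ \emph{regular} if it lies in a cube of $\mathcal Q$ and
\[
\tau(R)\le\frac{C_0}\kappa\,w(3R),
\]
where $C_0$ is a large constant depending only on $d$ and $p$. Set
\[
u:=\sup_{R\text{ regular}}\frac{w(3R)}{|R|}\one_R .
\]
Suppose that $Q\in\D$, $Q\subset P\in\mathcal Q$ and $w(3Q)/|Q|>\kappa|P|^{p-1}b(P)$. Among the cubes $R\in\D$ with $Q\subset R\subset P$, choose one which maximizes $w(3R)/|R|$. Then \eqref{bdiff} gives
\[
|R|^{p-1}b(R)\le C\frac{w(3R)}{|R|}+|P|^{p-1}b(P)\le\Big(C+\frac1\kappa\Big)\frac{w(3R)}{|R|}.
\]
By \eqref{taub}, $R$ is regular. It follows that $M_Pw\le u$ wherever $M_Pw>\kappa|P|^{p-1}b(P)$. As the cubes of $\mathcal Q$ are disjoint, the left hand side in the lemma is at most $\int u$.

The regular cubes have bounded size. By Vitali's lemma there are regular cubes $R_i$ such that the $3R_i$ are pairwise disjoint, and every regular $R$ satisfies $3R\subset9R_i$ for some $i$. Consequently $u\le3^d\sum_i\one_{9R_i}M(w\one_{9R_i})$. The definition of $[w]$, followed by \eqref{taub} and regularity, gives
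\[
\int_{\R^d}u\le C[w]\sum_i\tau(9R_i)\le\frac C\kappa[w]\sum_iw(3R_i)\le\frac C\kappa[w]\,w\Big(\bigcup_{P\in\mathcal Q}3P\Big).
\]
This proves Lemma \ref{weight}, and with it Theorem \ref{sparse}.\qed

\section{The Rubio de Francia square function and an $A_1$ counterexample}\label{s3}

In this section we prove Theorem \ref{rdf}. Frequencies are normalized so that $e^{2\pi i\xi x}$ has frequency $\xi$. Integrals, norms and Fourier coefficients of $1$-periodic functions refer to one period.

\subsection{Construction of the weight}
Let $A=\Z+[0,\frac12)$, $B=\Z+[\frac12,1)$, and $N_j=2^{j^2}$ for $j\ge0$. For almost every $x\in\R$ there is a least $j$ with $N_jx\in B$. The set where this index equals $j$ is a union of intervals $N_j^{-1}[l+\frac12,l+1)$ with $l\in\Z$. We call these intervals the \emph{gaps} of generation $j$. The gaps of all generations partition $\R$ up to a null set. For $0<\delta\le\frac12$ define
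\[
w_\delta(x):=\Big(\frac{|J|}{2|x-c_J|}\Big)^\delta,\qquad x\in J,
\]
where $J$ is a gap and $c_J$ is its center. Then $w_\delta\ge1$, and the average of $w_\delta$ on each gap is $(1-\delta)^{-1}$.

\begin{lemma}\label{A1}
We have $[w_\delta]_{A_1}\le16^\delta$.
\end{lemma}

\begin{proof}
For $-1\le t<1$, the average of $|x|^{-1/2}$ over $[t,1]$ is at most $4$. If an interval $I$ lies in a gap $J$, then dilating and reflecting about $c_J$ shows that $\av{w_{1/2}}_I\le4\inf_Iw_{1/2}$. If $I$ lies in no gap, then its intersection with any gap $J$ is either null or shares an endpoint with $J$. So the average of $w_{1/2}$ on each such intersection is at most $4$, and $\av{w_{1/2}}_I\le4$. Thus $Mw_{1/2}\le4w_{1/2}$ almost everywhere. By Jensen's inequality, $Mw_\delta\le(Mw_{1/2})^{2\delta}\le16^\delta w_\delta$.
\end{proof}

\subsection{Main line of proof}
The theorem is a consequence of the following quantitative statement.

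\begin{proposition}\label{lower}
For every integer $L\ge1$ there are a finite family $\cI$ of pairwise disjoint bounded intervals and a nonzero bounded function $f$ with compact support such that
\[
\int_\R(G_\cI f)^2w_\delta\ge\frac{L^\delta}{32}\int_\R|f|^2w_\delta .
\]
\end{proposition}

Indeed, choose $\delta$ with $16^\delta\le1+\varepsilon$. Modulating $f$ and translating $\cI$ accordingly changes neither side of the inequality. We may thus assume that the intervals obtained for $L=1,2,\dots$ are all pairwise disjoint. Let $\cI$ be the collection of all of them. Each $S_I$ is bounded on $L^2(w_\delta)$, because $A_1\subset A_2$. The operators $f\mapsto(S_If)_{I\in\cI'}$, with $\cI'\subset\cI$ finite, are therefore bounded from $L^2(w_\delta)$ to $L^2(w_\delta;\ell^2)$, but not uniformly so. The uniform boundedness principle provides $f\in L^2(w_\delta)$ with $G_\cI f\notin L^2(w_\delta)$. This proves Theorem \ref{rdf}, up to the proposition.

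\subsection{Proof of Proposition \ref{lower}}
We start with a single scale. Consider the $1$-periodic functions $\varphi$ which vanish on $B$ and are constant on all dyadic intervals of some fixed length, depending on $\varphi$. The map $\varphi\mapsto(\widehat\varphi(k))_{|k|\le L}$ sends this linear space onto $\mathbb C^{2L+1}$, since otherwise a nonzero trigonometric polynomial would vanish on $A$. We may therefore fix such a $\varphi$, with $\|\varphi\|_2=1$, for which
\[
h(x):=\sum_{|k|\le L}\widehat\varphi(k)e^{2\pi ikx}=\theta\sum_{|k|\le L}e^{2\pi ik(x-3/4)}
\]
for some $\theta>0$. Put $\sigma:=\|h\|_2^2=\theta^2(2L+1)\in(0,1]$ and
\[
U:=\Z+\Big[\frac34-\frac1{6L},\frac34+\frac1{6L}\Big]\subset B .
\]
On $U$ we have $h\ge\theta(2L+1)/2$, whence
\begin{equation}\label{peak}
\int_U|h|^2\ge\frac\sigma6 .
\end{equation}
Thus $\varphi$ lives on $A$, while a fixed proportion of its low frequency part lives near the center of $B$. The number $\sigma$ may be extremely small. We compensate by using many scales, and fix an integer $\nu\ge1$ with $(1-\sigma)^\nu\le\frac13$.

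\smallskip\noindent\emph{The function.} Let $s$ be a large integer, and set
\[
w(x):=w_\delta\Big(\frac x{2N_s}\Big),\qquad n_j:=\frac{N_{s+j}}{2N_s},\quad j\ge1 .
\]
By dilation, it suffices to prove the proposition with $w$ in place of $w_\delta$, for one value of $s$. The $n_j$ are powers of two, and $n_1$ and all the ratios $n_{j+1}/n_j$ tend to infinity with $s$. The interval $[0,1/(2N_s))$ meets no gap of generation at most $s$. Hence the rescaled gaps in $[0,1)$ are determined by the least $j\ge1$ with $n_jx\in B$. Define
\[
f(x):=\one_{[0,1)}(x)\prod_{j=1}^\nu\varphi(n_jx).
\]
For large $s$ the factors depend on disjoint sets of binary digits of $x$, so $\|f\|_2=1$. Moreover, $f$ is constant on the dyadic intervals of length $1/n_{\nu+1}$. Each such interval on which $f\ne0$ is a union of rescaled gaps, up to a null set. Therefore
\begin{equation}\label{fnorm}
\int_\R|f|^2w=\frac1{1-\delta}\le2 .
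\end{equation}
Consider also the pairwise disjoint sets
\[
E_j:=\big\{x\in[0,1):n_lx\in A\text{ for }1\le l<j,\ \ n_jx\in U\big\},\qquad1\le j\le\nu,
\]
and their union $E$. On $E$ we have $w\ge(3L/2)^\delta\ge L^\delta$. In view of \eqref{fnorm}, it is enough to find, for some large $s$, a family $\cI$ such that
\begin{equation}\label{goal}
\|G_\cI f\|_{L^2(E)}\ge\tfrac14 .
\end{equation}

\smallskip\noindent\emph{Approximation.} We shall use the following form of Fej\'er's lemma. If $F_0\in L^1(\R)$ and $F_1,\dots,F_\nu$ are bounded, measurable and $1$-periodic, then
\begin{equation}\label{fejer}
\lim_{s\to\infty}\int_\R F_0(x)\prod_{j=1}^\nu F_j(n_jx)\dd x=\int_\R F_0\ \prod_{j=1}^\nu\int_0^1F_j .
\end{equation}
When $F_1,\dots,F_\nu$ are trigonometric polynomials, this follows from the Riemann--Lebesgue lemma. In general, approximate first $F_0$ by a bounded function with compact support, and then each $F_j$ by its Fej\'er means.

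For an integer $D>L$, let
\[
\psi:=S_{[-D,D]}\one_{[0,1)},\qquad g(x):=\sum_{|k|\le D}\widehat\varphi(k)e^{2\pi ikx},\qquad
\widetilde f(x):=\psi(x)\prod_{j=1}^\nu g(n_jx).
\]
Expanding the square and using \eqref{fejer}, we find
\begin{equation}\label{approx}
\lim_{s\to\infty}\|f-\widetilde f\|_2^2=1-\|\psi\|_2^2\,\|g\|_2^{2\nu}.
\end{equation}
The right hand side tends to zero as $D\to\infty$.

\smallskip\noindent\emph{The intervals.} Take $s$ so large that $n_1\ge2D+1$ and $n_{j+1}\ge(2D+1)n_j$ for all $j$. For integers $k_j,\dots,k_\nu\in[-D,D]$ put
\[
\omega(k_j,\dots,k_\nu):=\sum_{l=j}^\nu k_ln_l+\Big[-\frac{n_j}2,\frac{n_j}2\Big).
\]
These intervals form a tree: $\omega(k_j,\dots,k_\nu)\subset\omega(k_{j+1},\dots,k_\nu)$ for $j<\nu$, and different values of $k_j$ give disjoint intervals. The function $\widetilde f$ is the sum over $(k_1,\dots,k_\nu)$ of the terms
\[
\psi(x)\prod_{l=1}^\nu\widehat\varphi(k_l)e^{2\pi ik_ln_lx},
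\]
and each term has its spectrum in $\omega(k_1,\dots,k_\nu)$. Let $\cI$ consist of the intervals
\[
I=\bigcup_{|k_j|\le L}\omega(k_j,k_{j+1},\dots,k_\nu),\qquad1\le j\le\nu,\quad L<|k_l|\le D\ \text{ for }j<l\le\nu .
\]
They are pairwise disjoint, because they are obtained by descending the tree and stopping at the first index with $|k_j|\le L$. For the interval $I$ just displayed,
\[
S_I\widetilde f(x)=\psi(x)\,h(n_jx)\prod_{l<j}g(n_lx)\prod_{l>j}\widehat\varphi(k_l)e^{2\pi ik_ln_lx}.
\]
Summing the squares gives the exact formula
\[
\big(G_\cI\widetilde f(x)\big)^2=|\psi(x)|^2\sum_{j=1}^\nu\big(\|g\|_2^2-\sigma\big)^{\nu-j}\,|h(n_jx)|^2\prod_{l<j}|g(n_lx)|^2 .
\]

\smallskip\noindent\emph{Conclusion.} We integrate the $j$-th term over $E_j$ only. By \eqref{fejer} and \eqref{peak},
\[
\liminf_{s\to\infty}\int_E(G_\cI\widetilde f)^2\ge\frac\sigma6\Big(\int_0^1|\psi|^2\Big)\sum_{j=1}^\nu\big(\|g\|_2^2-\sigma\big)^{\nu-j}\Big(\int_A|g|^2\Big)^{j-1}.
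\]
As $D\to\infty$, we have $\psi\to\one_{[0,1)}$ and $g\to\varphi$ in $L^2$, so the right hand side tends to
\[
\frac\sigma6\sum_{j=1}^\nu(1-\sigma)^{\nu-j}=\frac{1-(1-\sigma)^\nu}6\ge\frac19 .
\]
Finally, $G_\cI$ is sublinear and has norm at most one on $L^2(\R)$. Hence
\[
\|G_\cI f\|_{L^2(E)}\ge\|G_\cI\widetilde f\|_{L^2(E)}-\|f-\widetilde f\|_2 .
\]
By \eqref{approx}, taking first $D$ and then $s$ large enough gives \eqref{goal}. The proofs of Proposition \ref{lower} and Theorem \ref{rdf} are complete.\qed

\begin{remark}
Given $1\le r<\infty$, take $\delta=1/(2r)$. Lemma \ref{A1} shows that $(M(w_\delta^r))^{1/r}\le4w_\delta$. Therefore the weaker inequality
\[
\int_\R(G_\cI f)^2\,v\le C\int_\R|f|^2\,\big(M(v^r)\big)^{1/r},
\]
for arbitrary weights $v$, also fails for every finite $r$.
\end{remark}

\end{document}
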